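# A short proof of Obata rigidity for $Q$-curvature of order six, and of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Wu proved that a metric of constant sixth-order $Q$-curvature conformal to a closed positive Einstein metric is Einstein. We give a short proof that uses no local formula for $Q_6$ and no Weyl, Cotton or Bach tensor. It combines a pointwise inequality, obtained from Young's inequality and the minimum principle, with an integral inequality obtained from Bochner's formula. The same proof applies to the $Q$-curvature of every order $2k$ with $4\le 2k\le n$.

## 1. Introduction

For $1\le k\le n/2$, let $P_{2k,g}=(-\Delta_g)^k+\cdots$ be the GJMS operator [GJMS] of a Riemannian manifold $(M^n,g)$, where $\Delta=\operatorname{tr}\nabla^2$. Let $Q_{2k,g}$ be the associated $Q$-curvature [B]. For $2k<n$ it is defined by $P_{2k,g}1=\frac{n-2k}{2}Q_{2k,g}$.

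**Theorem.** *Let $(M^n,g_0)$ be a closed connected Einstein manifold with positive scalar curvature, and let $k$ be an integer with $2\le k\le n/2$. Suppose that $g=u^2g_0$, with $u$ smooth and positive, has constant $Q_{2k,g}=\Lambda$. Then $g$ is Einstein, $R_g>0$, and*
$$
\Lambda=\Big(\frac{R_g}{n(n-1)}\Big)^{k}\prod_{i=1-k}^{k-1}\Big(\frac n2+i\Big)>0 .
$$
*Moreover, $g=\lambda^2g_0$ for a constant $\lambda>0$, unless $(M,g_0)$ is a round sphere up to scale. In the round case, $g=\lambda^2\psi^*g_0$ for a conformal diffeomorphism $\psi$.*

For $k=3$ and $n\ge 6$ the formula reads $\Lambda=\frac{(n^2-4)(n^2-16)}{32n^2(n-1)^3}R_g^3$, and the statement is exactly Theorem A of Lin and Wu [LW].

### Previous results

The case $k=1$ is Obata's theorem [O]. Vétois [V] proved the case $k=2$. See Gursky [Gu] for an earlier form of his identity, and Case [C] and Li–Wei [LiW] for simplifications and extensions. On the round sphere all these orders are covered by C.-S. Lin [L], Chang–Yang [CY] and Wei–Xu [WX]. Case and Gover [CG, §4.2] list the higher-order problem on Einstein manifolds as open.

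Lin and Wu [LW] settled $k=3$. They first prove two positivity statements by a continuity argument. Starting from the local formula for $Q_6$, they then construct a vector field whose divergence they split into about a dozen nonnegative groups of terms, with coefficients rational in $n$. To our knowledge this is the only earlier proof for $k=3$, and the problem on general Einstein manifolds was open for $k\ge4$.

### What is new

We give a much shorter proof of the Lin–Wu theorem, which also proves the cases $k\ge4$. It replaces the sixth-order divergence identity by two statements about scalar curvature, Propositions A and B below. The critical dimension $n=2k$ is treated together with the others.

### Results used

Besides textbook analysis, we use the following three facts. Their sixth-order versions are also used in [LW].

**(F1) Conformal covariance** [GJMS, B]. Let $g=u^2g_0$ and $1\le k\le n/2$. If $2k<n$, then
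$$P_{2k,g_0}u^{\frac n2-k}=\big(\tfrac n2-k\big)Q_{2k,g}\,u^{\frac n2+k}.$$
If $2k=n$, then $P_{n,g_0}\log u+Q_{n,g_0}=Q_{n,g}u^n$.

**(F2) Factorization** [Go, Theorems 1.1 and 1.2]. If $\operatorname{Ric}_{g_0}=(n-1)g_0$ and $1\le k\le n/2$, then in our sign convention
$$
P_{2k,g_0}=\prod_{i=1}^k\Big(-\Delta+\big(\tfrac n2-i\big)\big(\tfrac n2+i-1\big)\Big),\qquad Q_{2k,g_0}=\prod_{i=1-k}^{k-1}\big(\tfrac n2+i\big).
$$

**(F3) Obata's theorem** [O]. Let $(M,g_0)$ be as in the Theorem. A conformal metric of constant scalar curvature is Einstein. It equals $\lambda^2g_0$ unless $(M,g_0)$ is a round sphere, in which case it equals $\lambda^2\psi^*g_0$ with $\psi$ conformal.

## 2. Two propositions, and the proof of the Theorem

Scale $g_0$ so that $\operatorname{Ric}_{g_0}=(n-1)g_0$. Put $m=n/2\ge2$, which need not be an integer. All functions are smooth. Derivatives, norms and integrals refer to $g_0$.

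For a positive function $v=e^{\varphi}$, set
$$
S(v)=\frac{v^2R_{v^2g_0}}{n(n-1)}=1-\frac{\Delta\varphi+(m-1)|\nabla\varphi|^2}{m}.
$$
Note that $S$ is concave in $\varphi$. For integers $j$, define
$$
\Pi_j=\prod_{i=1}^{j}\Big(1-\frac{\Delta}{(m-i)(m+i-1)}\Big)\qquad(0\le j<m),
$$
$$
N_j(v)=v^{m-j}\Big(1-\frac{\Delta\varphi+(m-j)|\nabla\varphi|^2}{m+j-1}\Big)\qquad(1\le j\le m),
$$
where $\Pi_0$ is the identity. The operator $\Pi_j$ is self-adjoint and invertible on $C^\infty(M)$, and $\Pi_j1=1$. By the minimum principle, applied to each factor, $\Pi_j^{-1}$ maps positive functions to positive functions.

If $j<m$, then $N_j(v)$ is the last factor of $\Pi_j$ applied to $v^{m-j}$. Thus
$$
\Pi_{j-1}N_j(v)=\Pi_j\,v^{m-j}\qquad(1\le j<m). \tag{1}
$$
By (F2), both cases of (F1) take the single form
$$
\Pi_{k-1}N_k(u)=\frac{Q_{2k,u^2g_0}}{Q_{2k,g_0}}\,u^{m+k}\qquad(1\le k\le m). \tag{2}
$$
Finally, put
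$$
\mathcal V(u)=\int u^{n+1},\qquad \mathcal E(u)=\int u^{n-1}\big(1+|\nabla\log u|^2\big).
$$
Since $-\int u^{n-1}\Delta\log u=(n-1)\int u^{n-1}|\nabla\log u|^2$, we have
$$
\int u^{n-1}S(u)=\mathcal E(u)=\int u^{m+k-1}N_k(u). \tag{3}
$$

**Proposition A.** *Let $j$ be an integer with $1\le j\le m$, and put $s=m-j$ and $q=m+j$. Suppose that positive functions $u,v,w$ satisfy*
$$
\Pi_{j-1}N_j(v)=u^{q},\qquad \Pi_{j-1}\,w^{s+1}=u^{q-1}.
$$
*Then*
$$
S(v)\ge\Big(\frac{w^{(s+1)q}}{v^{s(q-1)}}\Big)^{1/m}.
$$

**Proposition B.** *If positive functions $u,v$ satisfy $S(v)\ge u^2$, then $\mathcal E(u)\ge\mathcal V(u)$.*

These are proved in Sections 3 and 4.

### Proof of the Theorem

**Step 1: normalization.** The integral of the left side of (2) is $\int N_k(u)=\int u^{m-k}>0$. Hence $\Lambda>0$. After multiplying $u$ by a constant, we may assume that $\Lambda=Q_{2k,g_0}$, that is,
$$
\Pi_{k-1}N_k(u)=u^{m+k}. \tag{4}
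$$

**Step 2: a closed chain of conformal factors.** Define positive functions $u_0,\dots,u_k$ by
$$
u_j^{\,m-j}=\Pi_j^{-1}\big(u^{m+j}\big)\quad(0\le j<k),\qquad u_k=u,
$$
and put $\zeta_j=(u_j/u)^{m-j}$. Then $u_0=u_k=u$, so $\zeta_0=\zeta_k=1$. By (1) and (4), Proposition A applies with $v=u_j$ and $w=u_{j-1}$ for $1\le j\le k$. Since $(s+1)q-s(q-1)=2m$, it gives
$$
S(u_j)\ge u^2\Big(\frac{\zeta_{j-1}^{\,m+j}}{\zeta_j^{\,m+j-1}}\Big)^{1/m}>0\qquad(1\le j\le k). \tag{5}
$$

**Step 3: averaging over the chain.** Let $t_j=\frac{\kappa}{(m+j)(m+j-1)}$, with $\kappa>0$ chosen so that $t_1+\dots+t_k=1$. Put $v=\prod_{j=1}^k u_j^{t_j}$. The concavity of $S$, the AM–GM inequality and (5) give
$$
S(v)\ \ge\ \sum_{j=1}^k t_jS(u_j)\ \ge\ \prod_{j=1}^kS(u_j)^{t_j}\ \ge\ u^2\prod_{j=1}^k\bigg(\frac{\zeta_{j-1}^{1/(m+j-1)}}{\zeta_j^{1/(m+j)}}\bigg)^{\kappa/m}=u^2,
$$
because the last product telescopes. Proposition B now gives $\mathcal E(u)\ge\mathcal V(u)$.

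**Step 4: equality.** Write $\zeta=\zeta_{k-1}$ and $p=(m+k)/m>1$. By self-adjointness, (4) and (3),
$$
\int u^{n+1}\zeta=\int u^{m+k}\,\Pi_{k-1}^{-1}\big(u^{m+k-1}\big)=\int N_k(u)\,u^{m+k-1}=\mathcal E(u).
$$
For $j=k$, (5) says that $S(u)\ge u^2\zeta^p$. Also $\zeta^p\ge1+p(\zeta-1)$, with equality only where $\zeta=1$. Therefore
$$
\begin{aligned}
\mathcal E(u)=\int u^{n-1}S(u)\ \ge\ \int u^{n+1}\zeta^p\ &\ge\ \int u^{n+1}\big(1+p(\zeta-1)\big)\\
&=\ \mathcal E(u)+(p-1)\big(\mathcal E(u)-\mathcal V(u)\big)\ \ge\ \mathcal E(u).
\end{aligned}
$$
Equality holds throughout. So $\zeta\equiv1$ and $S(u)\equiv u^2$, which means $R_g\equiv n(n-1)$.

By (F3), $g$ is Einstein and has the stated form. The formula for $\Lambda$ holds in the present normalization by (F2), and it is invariant under constant rescaling of $g$. ∎

## 3. Proof of Proposition A

On the round sphere one can prove Proposition A by comparing $u$ with the conformal factors of Möbius transformations, using Young's inequality. On a general Einstein manifold these comparison functions do not exist on $M$. They do exist on the total space of a vector bundle over $M$, and we apply the minimum principle there.

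The bundle is the spacelike part of the standard tractor bundle, and $D_s$ below is the corresponding part of Thomas's $D$-operator [BEG]. Identity (6) is of the kind used in Gover's proof of (F2) [Go]. No tractor calculus is assumed.

### 3.1. A commutation identity

Let $\mathcal T=\mathbb R\oplus TM$, with the direct sum metric and the metric connection
$$
\nabla_Y(\alpha,\beta)=\big(Y\alpha-\langle\beta,Y\rangle,\ \nabla_Y\beta+\alpha Y\big).
$$
Its connection Laplacian is
$$
\Delta(\alpha,\beta)=\big(\Delta\alpha-2\operatorname{div}\beta-n\alpha,\ \Delta\beta+2\nabla\alpha-\beta\big).
$$
Polynomials in $\Delta$, such as $\Pi_j$, thus act on sections of $\mathcal T$. For a real number $s$ and a function $z$, put
$$
L_s=-\Delta+s(n-1-s),\qquad D_sz=\big(-\Delta z+s(s+1)z,\ (n-2-2s)\nabla z\big).
$$
We claim that
$$
L_{s+1}D_s=D_{s+1}L_s. \tag{6}
$$
Write $\ell=-\Delta$ on functions. The Einstein condition gives $\Delta\nabla f=\nabla\Delta f+(n-1)\nabla f$, and hence
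$$
L_{s+1}(\alpha,\nabla f)=\Big([\ell+(s+2)(n-1-s)]\alpha-2\ell f,\ \ \nabla\big([\ell+s(n-3-s)]f-2\alpha\big)\Big).
$$
With $d=n-2-2s$, the two components of (6) therefore reduce to
$$
\begin{aligned}
{}[\ell+(s+2)(n-1-s)]\,[\ell+s(s+1)]-2d\,\ell&=[\ell+(s+1)(s+2)]\,[\ell+s(n-1-s)],\\
d\,[\ell+s(n-3-s)]-2\,[\ell+s(s+1)]&=(d-2)\,[\ell+s(n-1-s)].
\end{aligned}
$$
Both follow by comparing coefficients of powers of $\ell$. This proves (6).

For $v=e^\varphi$, define a function $y$ and a section $\tau$ by
$$
y=v^s\big(n-1-s-\Delta\varphi-s|\nabla\varphi|^2\big),\qquad \tau=(y,0)+(n-2-2s)\,v^s\,(-1,\nabla\varphi).
$$
If $s\neq0$, then $y=L_s(v^s/s)$ and $\tau=D_s(v^s/s)$, so (6) gives $L_{s+1}\tau=D_{s+1}y$. By continuity in $s$, this last identity also holds for $s=0$.

Now let $s=m-j$ and $v$ be as in Proposition A. Then $y=(q-1)N_j(v)$ and $n-2-2s=2(j-1)$. We claim that
$$
\Pi_{j-1}\,y=(q-1)u^q,\qquad \Pi_{j-1}\,\tau=\big((q-1)u^q,\ 0\big). \tag{7}
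$$
The first equation is a hypothesis. If $j=1$, then $\tau=(y,0)$ and the second is immediate. If $j\ge2$, then $\Pi_{j-1}$ is a constant multiple of $L_{m-1}\cdots L_{s+1}$. Iterating (6) and using $D_{m-1}z=(L_{m-1}z,0)$, we get
$$
L_{m-1}\cdots L_{s+1}\tau=D_{m-1}L_{m-2}\cdots L_{s+1}y=(L_{m-1}\cdots L_{s+1}y,\ 0),
$$
where $L_{m-2}\cdots L_{s+1}$ is the empty product if $j=2$. This proves (7).

### 3.2. The horizontal Laplacian

Write points of the total space of $\mathcal T$ as $(x,b)$, with $b=(b_0,b')\in\mathbb R\oplus T_xM$. For a smooth function $\Phi(x,b)$, set
$$
\Delta_H\Phi(x,b)=\sum_{i=1}^n\frac{d^2}{dt^2}\Big|_{t=0}\Phi\big(\gamma_i(t),b^{(i)}(t)\big).
$$
Here $\gamma_i(t)=\exp_x(te_i)$ for an orthonormal basis $(e_i)$ of $T_xM$, and $b^{(i)}(t)$ is the parallel transport of $b$ along $\gamma_i$ in $\mathcal T$. This is the usual horizontal Laplacian. The sum is the trace of the Hessian at $0$ of a smooth function on $T_xM$, so it is independent of the basis and smooth in $(x,b)$.

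Let $\Pi^H$ be the operator obtained from $\Pi_{j-1}$ by replacing $\Delta$ with $\Delta_H$. Put
$$
a=\sqrt{1+|b|^2},\qquad \rho=a+b_0>0 .
$$
We need three properties.

**(i)** *For a function $f$ on $M$ and a section $\sigma$ of $\mathcal T$,*
$$
\Delta_Hf=\Delta f,\qquad \Delta_H(af)=a\,\Delta f,\qquad \Delta_H\langle b,\sigma\rangle=\langle b,\Delta\sigma\rangle .
$$

These follow from the definition, since parallel transport preserves the metric of $\mathcal T$.

**(ii)** *If $\Pi^H\Phi\ge0$, then $\Phi\ge0$.*

It suffices to treat one factor, so suppose that $\Phi\ge c^{-1}\Delta_H\Phi$ with $c>0$. Each set $\{|b|=r\}$ is compact and is preserved by parallel transport. At a minimum point of $\Phi$ on this set we have $\Delta_H\Phi\ge0$, and hence $\Phi\ge0$.

**(iii)** $\Pi^H\rho^{-s-1}=\rho^{1-q}$.

For $j=1$ both sides equal $\rho^{-m}$, so let $j\ge2$. A parallel section along a unit-speed geodesic $\gamma$ satisfies $\dot b_0=\langle b',\dot\gamma\rangle$ and $\ddot b_0=-b_0$. Hence, on $\{|b|=r\}$,
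$$
\Delta_HF(b_0)=(r^2-b_0^2)F''(b_0)-nb_0F'(b_0).
$$
The Laplacian of the unit sphere $S^n\subset\mathbb R^{n+1}$ acts on functions $F(rx_1)$ by the same formula. It therefore suffices to prove $\Pi_{j-1}\rho^{-s-1}=\rho^{1-q}$ on $S^n$, with $\rho=\sqrt{1+r^2}+rx_1$. There $\rho^{-2}g_{S^n}$ is the pullback of $g_{S^n}$ by a Möbius transformation, so it has the same $Q$-curvatures as $g_{S^n}$. The identity follows from (1) and (2) on $S^n$, with index $j-1$ and conformal factor $1/\rho$.

### 3.3. The comparison

Consider the function
$$
\Phi=a\,y+\langle b,\tau\rangle+\rho^{-s-1}-q\,w^{s+1}.
$$
By (7), (i), (iii) and the hypothesis on $w$,
$$
\Pi^H\Phi=(q-1)u^q\rho+\rho^{1-q}-qu^{q-1}=\rho^{1-q}\big[(q-1)(u\rho)^q+1-q(u\rho)^{q-1}\big].
$$
The bracket is nonnegative by Young's inequality. By (ii), $\Phi\ge0$ everywhere.

Fix $x\in M$. The hypotheses and the conclusion of Proposition A are unchanged under the constant rescaling
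$$
(u,v,w)\mapsto\big(\lambda^{s/q}u,\ \lambda v,\ \lambda^{\theta}w\big),\qquad \theta=\frac{s(q-1)}{(s+1)q}<1 .
$$
We may therefore assume that $w(x)=v(x)$. We must then show that $S(v)\ge v^2$ at $x$.

Choose $b\in\mathcal T_x$ by
$$
b'=-\frac{\nabla\varphi}{v},\qquad b_0=\frac{1-|\nabla\varphi|^2-v^2}{2v}.
$$
Then $a=\frac{1+|\nabla\varphi|^2+v^2}{2v}$ and $\rho=1/v$. Consequently
$$
\begin{aligned}
a\,y+\langle b,\tau\rangle&=\rho\,y+2(j-1)v^s\big(\langle b',\nabla\varphi\rangle-b_0\big)\\
&=v^{s-1}\Big[q-1-\Delta\varphi-s|\nabla\varphi|^2+(j-1)\big(v^2-1-|\nabla\varphi|^2\big)\Big]\\
&=m\,v^{s-1}S(v)+(j-1)v^{s+1}.
\end{aligned}
$$
Since $\rho^{-s-1}=w^{s+1}=v^{s+1}$ at this point and $q=m+j$, we obtain
$$
0\le\Phi(x,b)=m\,v^{s-1}\big(S(v)-v^2\big).\qquad∎
$$

## 4. Proof of Proposition B

The statement is suggested by Hijazi's inequality [H]. The hypothesis says that the first eigenvalue of the conformal Laplacian of $u^2g_0$ is at least that of the unit sphere. If $g_0$ has a real Killing spinor, the conclusion follows by testing Hijazi's bound for the Dirac operator on that spinor. The proof below needs no spinors. We prove two weighted estimates for $\Pi_1^{-1}$ and interpolate between them.

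Write $S=S(v)>0$ and $\omega=\nabla\log v$. Given a function $h$, put
$$
z=\Pi_1^{-1}h,\qquad X=\frac{\nabla z}{m-1},\qquad\text{so that}\qquad h=z-\frac{\operatorname{div}X}{m}.
$$
The two estimates are
$$
\int v\,\big(z^2+|X|^2\big)\le\int\frac vS\,h^2, \tag{8}
$$
$$
\int\frac Sv\,\big(z^2+|X|^2\big)\le\int\frac1v\,h^2. \tag{9}
$$

For $\varepsilon=\pm1$ and any function $f$, integration by parts gives
$$
\int v^\varepsilon Sf=\int v^\varepsilon\Big[f+\frac1m\langle\omega,\nabla f\rangle-\frac{m-1-\varepsilon}{m}|\omega|^2f\Big] \tag{10}
$$
and
$$
\int v^\varepsilon zh=\int v^\varepsilon\Big[z^2+\frac{m-1}m|X|^2+\frac\varepsilon m\,z\langle\omega,X\rangle\Big].
$$
Combining these with $f=z^2$, we get
$$
\int v^\varepsilon\big(2zh-Sz^2\big)=\int v^\varepsilon\Big[z^2+\frac{m-1+\varepsilon}{m}|X|^2+\frac{m-1-\varepsilon}{m}|X-z\omega|^2\Big]. \tag{11}
$$
The last term is nonnegative because $m\ge2$.

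**Proof of (8).** Take $\varepsilon=1$ in (11) and use $2zh-Sz^2\le h^2/S$.

**Proof of (9).** This is a version of Obata's computation. Let $H=\nabla X$, which is symmetric, and let $H^\circ$ be its trace-free part. We have $h^2=2zh-z^2+(\operatorname{tr}H)^2/m^2$. Take $\varepsilon=-1$ in (11), and also in (10) with $f=|X|^2$. This gives
$$
\int\frac{h^2-S(z^2+|X|^2)}{v}\ \ge\ \int\frac1v\Big[\frac4n\Big(\frac{(\operatorname{tr}H)^2}{n}-|X|^2-H(X,\omega)\Big)+|\omega|^2|X|^2\Big]. \tag{12}
$$
Bochner's formula reads
$$
\operatorname{div}\big(H(X)-(\operatorname{tr}H)X\big)=|H^\circ|^2-\frac{n-1}{n}(\operatorname{tr}H)^2+(n-1)|X|^2 .
$$
The vector field on the left equals $nH^\circ(X)-(n-1)H(X)$. Multiplying by $1/v$ and integrating by parts, we find
$$
(n-1)\int\frac1v\Big(\frac{(\operatorname{tr}H)^2}{n}-|X|^2-H(X,\omega)\Big)=\int\frac1v\Big(|H^\circ|^2-nH^\circ(X,\omega)\Big).
$$
So the right side of (12) equals
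$$
\int\frac1v\Big[\frac{4|H^\circ|^2}{n(n-1)}-\frac{4H^\circ(X,\omega)}{n-1}+|\omega|^2|X|^2\Big].
$$
Since $H^\circ$ is symmetric and trace-free, its operator norm is at most $\sqrt{(n-1)/n}\,|H^\circ|$. The bracket is therefore at least
$$
\Big(\frac{2|H^\circ|}{\sqrt{n(n-1)}}-|\omega||X|\Big)^2\ge0 .
$$
This proves (9).

**Interpolation.** By Stein–Weiss interpolation [SW], the estimate with the geometric means of the weights in (8) and (9) also holds:
$$
\int\sqrt S\,\big(z^2+|X|^2\big)\le\int\frac{h^2}{\sqrt S}. \tag{13}
$$
For completeness, here is the argument. Define a linear operator by $Af=S^{1/4}(z,X)$, where $(z,X)$ is formed from $h=S^{1/4}f$, and extend it to complex-valued $f$. With $\mu=v^{1/2}S^{-1/4}$, estimates (8) and (9) say that $\|\mu^{\pm1}Af\|_2\le\|\mu^{\pm1}f\|_2$. In particular, $A$ is bounded on $L^2$. For real $f$, the function
$$
G(\xi)=\int\big\langle\mu^{\xi}A(\mu^{-\xi}f),\,Af\big\rangle
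$$
is entire and is bounded on the strip $|\operatorname{Re}\xi|\le1$. On both boundary lines, $|G|\le\|f\|_2\|Af\|_2$. The three-lines theorem gives $\|Af\|_2^2=G(0)\le\|f\|_2\|Af\|_2$, which is (13).

**Conclusion.** Take $h=u^{m+1}$. Since $\sqrt S\ge u$, (13) gives
$$
\int u\,\big(z^2+|X|^2\big)\le\int\frac{h^2}{u}=\mathcal V(u).
$$
Integration by parts and the Cauchy–Schwarz inequality now yield
$$
\mathcal V(u)=\int u^mh=\int u^m\big(z+\langle\nabla\log u,X\rangle\big)\le\mathcal E(u)^{1/2}\Big(\int u\,\big(z^2+|X|^2\big)\Big)^{1/2}\le\mathcal E(u)^{1/2}\,\mathcal V(u)^{1/2}.
$$
Hence $\mathcal V(u)\le\mathcal E(u)$. This proves Proposition B and completes the proof of the Theorem. ∎

## References

[BEG] T. N. Bailey, M. G. Eastwood and A. R. Gover, *Thomas's structure bundle for conformal, projective and related structures*, Rocky Mountain J. Math. **24** (1994), 1191–1217.

[B] T. P. Branson, *Sharp inequalities, the functional determinant, and the complementary series*, Trans. Amer. Math. Soc. **347** (1995), 3671–3742.

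[C] J. S. Case, *The Obata–Vétois argument and its applications*, J. Reine Angew. Math. **815** (2024), 23–40.

[CG] J. S. Case and A. R. Gover, *The GJMS operators in geometry, analysis and physics*, J. London Math. Soc. (2) **113** (2026), e70375.

[CY] S.-Y. A. Chang and P. C. Yang, *On uniqueness of solutions of $n$-th order differential equations in conformal geometry*, Math. Res. Lett. **4** (1997), 91–102.

[Go] A. R. Gover, *Laplacian operators and $Q$-curvature on conformally Einstein manifolds*, Math. Ann. **336** (2006), 311–334.

[GJMS] C. R. Graham, R. Jenne, L. J. Mason and G. A. J. Sparling, *Conformally invariant powers of the Laplacian, I: Existence*, J. London Math. Soc. (2) **46** (1992), 557–565.

[Gu] M. J. Gursky, *Uniqueness of the functional determinant*, Comm. Math. Phys. **189** (1997), 655–665.

[H] O. Hijazi, *A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors*, Comm. Math. Phys. **104** (1986), 151–162.

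[LiW] M. Li and J. Wei, *A remark on the Case–Gursky–Vétois identity and its applications*, Proc. Amer. Math. Soc. **153** (2025), 3417–3430.

[L] C.-S. Lin, *A classification of solutions of a conformally invariant fourth order equation in $\mathbb R^n$*, Comment. Math. Helv. **73** (1998), 206–231.

[LW] D. Lin and W. Wu, *Rigidity of conformal metrics with constant sixth-order $Q$-curvature*, arXiv:2610.06573 (2026).

[O] M. Obata, *The conjectures on conformal transformations of Riemannian manifolds*, J. Differential Geom. **6** (1971), 247–258.

[SW] E. M. Stein and G. Weiss, *Interpolation of operators with change of measures*, Trans. Amer. Math. Soc. **87** (1958), 159–172.

[V] J. Vétois, *Uniqueness of conformal metrics with constant $Q$-curvature on closed Einstein manifolds*, Potential Anal. **61** (2024), 485–500.

[WX] J. Wei and X. Xu, *Classification of solutions of higher order conformally invariant equations*, Math. Ann. **313** (1999), 207–228.
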